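\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\comp}[1]{\textsf{\small #1}}
\newcommand{\cP}{\comp{P}}
\newcommand{\cNP}{\comp{NP}}
\newcommand{\coNP}{\comp{coNP}}
\newcommand{\CERT}[1]{\comp{CERT}[#1]}
\newcommand{\UNSAT}[1]{\comp{UNSAT}[#1]}
\newcommand{\key}[1]{\underline{#1}}
\newcommand{\Next}{\mathit{Next}}
\newcommand{\Prev}{\mathit{Prev}}
\newcommand{\Succ}{\mathit{Succ}}
\newcommand{\Lit}{\mathit{Lit}}
\newcommand{\Pop}{\mathit{Pop}}
\newcommand{\pin}{p_{\mathrm{in}}}
\newcommand{\pacc}{p_{\mathrm{acc}}}
\newcommand{\nat}{\mathbb{N}}

\begin{document}

\title{No Dichotomy for Consistent Query Answering under Primary Keys}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We study consistent query answering under primary keys. A repair of a database keeps one fact for each key, and a query is certain if it holds in all repairs. The dichotomy conjecture states that, for every Boolean conjunctive query, deciding certainty is in P or coNP-complete. We show that the conjecture is false unless P${}={}$NP. There are infinitely many conjunctive queries, each over one relation and without constants, whose certainty problems are coNP-intermediate and pairwise incomparable. We also show that every union of conjunctive queries has the same complexity as a single one, and that it is undecidable whether certainty of a given conjunctive query is first-order definable.
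\end{abstract}

\section{Introduction}
\label{sec:intro}

{\em Consistent query answering} is the task of drawing reliable conclusions from a database that violates its integrity constraints~\cite{abc99}. The most common constraints are primary keys. A {\em repair} keeps exactly one fact from each group of facts that share a key, and a query is {\em certain} if it is true in every repair. The cost of deciding certainty depends on the query. For example, with keys underlined, certainty of
\[
\exists x.\exists y.\exists z.\ R(\key{x},y)\wedge S(\key{y},z)
\]
can be tested by a first-order sentence, while certainty of
\[
\exists x.\exists y.\exists z.\ R(\key{x},z)\wedge S(\key{y},z)
\]
is \coNP-complete~\cite{cm05,fm07}.

The central open problem in this area is the {\em dichotomy conjecture}: for every Boolean conjunctive query, certainty is in \cP{} or \coNP-complete~\cite{ak09,kp12,fpss23}. Koutris and Wijsen proved it for {\em self-join-free} queries, in which no relation occurs twice~\cite{kw17}. With self-joins, it has been confirmed for path queries~\cite{kow21}, rooted tree queries~\cite{kow24}, and queries with two atoms~\cite{pss24}. To our knowledge, the general case has remained open, both for single queries and for unions.

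In this paper, we refute the conjecture, assuming $\cP\neq\cNP$. The assumption is necessary, since otherwise all certainty problems are in \cP. Our setting is close to that of Bonakdarpour and Finkbeiner~\cite{bf19}, who study repairs of Kripke structures. In their lower bounds, the branches that a repair keeps represent a truth assignment. To stop the repair from discarding the constraints, they number the branches with a counter and require that keeping one number forces keeping the next. We build similar forcing chains from database facts, indexed by the configurations of a counter machine, and use them for an {\em upper} bound as well. A Boolean variable presents a real choice only if its whole chain is in the database. The machine therefore controls how many variables a database of a given size can contain.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l||c|c|}
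\hline
 & {\bf Self-join-free}~\cite{kw17} & {\bf All conjunctive queries}\\
\hline\hline
\cP{} or \coNP-complete & yes & no$^{*}$ {\em (Theorem~\ref{thm:main})}\\
\hline
Complexity $n^{\Theta(\log n)}$ & does not occur$^{\dagger}$ & occurs$^{\dagger}$ {\em (Theorem~\ref{thm:eth})}\\
\hline
Recognizing \cP & decidable & undecidable$^{*}$ {\em (Theorem~\ref{thm:meta})}\\
\hline
Recognizing first-order & decidable & undecidable {\em (Theorem~\ref{thm:fo})}\\
\hline
\end{tabular}
\vspace{2mm}
\caption{Data complexity of certainty under primary keys. Entries marked $*$ assume $\cP\neq\cNP$, and entries marked $\dagger$ assume the exponential time hypothesis.}
\label{tab:results}
\end{table}

Table~\ref{tab:results} compares our results with the self-join-free case. We obtain them in three stages:

\begin{itemize}
\item {\bf Unions.} \ For every set $A\subseteq\nat$ that a counter machine decides in polynomial time, there is a union of conjunctive queries whose certainty problem is equivalent to unsatisfiability of 3-CNF formulas with variable indices in $A$.

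\item {\bf Single queries.} \ For every union of conjunctive queries, there is a single conjunctive query, over one relation and without constants, whose certainty problem is polynomial-time equivalent.

\item {\bf Classification.} \ Suitable sets $A$ give infinitely many incomparable intermediate problems, an explicit problem of quasi-polynomial complexity, and the undecidability of tractability. A variant of the construction shows that first-order definability is undecidable.
\end{itemize}

\paragraph*{Organization} Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:example} illustrates the two gadgets that we use, and Section~\ref{sec:problem} defines the decision problems. Sections~\ref{sec:unions} and~\ref{sec:single} treat unions and single queries, and Section~\ref{sec:class} derives the results in Table~\ref{tab:results}. Related work is covered in Section~\ref{sec:related}, and open questions in Section~\ref{sec:conclusion}.

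\section{Preliminaries}
\label{sec:prelim}

\subsection{Databases and Repairs}

We fix an infinite set of {\em constants} that includes $\nat$. A {\em schema} is a finite set of relation symbols. Each symbol has an arity $n$ and a key length $k$ with $1\le k\le n$. Its first $k$ positions form the {\em key}, which we underline. A {\em fact} is an expression $R(a_1,\dots,a_n)$ with constants $a_i$.

\begin{definition}
A {\em database} $D$ is a finite set of facts. A {\em block} of $D$ is a maximal nonempty set of facts of $D$ with the same relation symbol and the same key. A {\em repair} of $D$ is a subset of $D$ that contains exactly one fact from each block.
\end{definition}

The size $|D|$ is the number of facts. Suppose that the first $g$ positions of every relation belong to the key, and let $\bar b$ be a tuple of $g$ constants. The {\em slice} $D[\bar b]$ consists of the facts that begin with $\bar b$, with this prefix removed. Each block lies within one slice, so different slices are repaired independently.

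For databases $D_1,D_2$ over the same schema, let $D_1\sqcap D_2$ be the set of facts that form a one-element block in both.

\begin{lemma}
\label{lem:double}
All repairs $r_1$ of $D_1$ and $r_2$ of $D_2$ satisfy $r_1\cap r_2\supseteq D_1\sqcap D_2$, and some pair of repairs satisfies $r_1\cap r_2= D_1\sqcap D_2$.
\end{lemma}

\begin{proof}
A one-element block belongs to every repair. If a key has a block in both databases, then we can choose different facts from the two blocks, unless they are the same one-element set.\qed
\end{proof}

\subsection{Conjunctive Queries}

An {\em atom} is like a fact, but may contain variables. A {\em conjunctive query} (CQ) is a nonempty conjunction of atoms. All queries are Boolean: every variable is existentially quantified, and we omit the quantifiers. A {\em match} of a CQ in a set of facts is an assignment to the variables that sends every atom into the set. A {\em union of conjunctive queries} (UCQ) is a nonempty finite disjunction of CQs. It is {\em true} if some disjunct has a match, and it is {\em certain} in $D$ if it is true in all repairs of $D$. Queries are monotone: adding facts preserves truth.

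A fact is {\em idle} for a query if it is not an instance of any atom of the query.

\begin{lemma}
\label{lem:idle}
Deleting a block that contains an idle fact does not change whether the query is certain.
\end{lemma}

\begin{proof}
A falsifying repair of the smaller database remains falsifying when we add the idle fact. By monotonicity, a falsifying repair of the larger database remains falsifying when we remove its fact from that block.\qed
\end{proof}

\subsection{Counter Machines}

A {\em counter machine} $M$ has $d\ge1$ counters over $\nat$ and finitely many states, including distinct states $\pin$ and $\pacc$. A state is either halting or carries one of the following instructions:
\begin{itemize}
\item $\mathsf{inc}(j,p')$: increment counter $j$ and go to $p'$;
\item $\mathsf{dec}(j,p',p'')$: if counter $j$ is zero, go to $p'$, and otherwise decrement it and go to $p''$.
\end{itemize}
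The state $\pacc$ is halting. On input $i$, the machine starts in the configuration $(\pin;i,0,\dots,0)$. It {\em accepts} $i$ if it reaches $(\pacc;0,\dots,0)$. Counter machines compute all computable functions, and their halting problem is undecidable~\cite{minsky67}.

We call $A\subseteq\nat$ {\em admissible} if some counter machine accepts exactly the numbers in $A$ and halts on every input $i$ after a number of steps polynomial in $i$. Clearing the counters before acceptance costs only polynomially many additional steps.

\section{Motivating Example}
\label{sec:example}

A conference publishes its room assignment in a printed program and online. Both sources have the paper as their key, but the printed program lists one paper twice (Table~\ref{tab:rooms}). Consider the query
\[
\mathit{Printed}(\key{x},y)\wedge\mathit{Online}(\key{x},y).
\]
A repair can avoid a match for the second paper by keeping room A in the printed program. It cannot avoid the match for the first paper. By Lemma~\ref{lem:double}, the unavoidable matches always form a partial function from papers to rooms. A {\em doubled} atom of this kind thus gives the query access to a function, on any database, and leaves the repair no decision to make. We use doubled atoms to obtain a successor function.

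\begin{table}[t]
\centering
\begin{tabular}{|c|c|}
\hline
\multicolumn{2}{|c|}{$\mathit{Printed}$}\\ \hline
\key{Paper} & Room\\ \hline
1 & A\\ \hline
2 & A\\
2 & B\\ \hline
\end{tabular}
\qquad
\begin{tabular}{|c|c|}
\hline
\multicolumn{2}{|c|}{$\mathit{Online}$}\\ \hline
\key{Paper} & Room\\ \hline
1 & A\\ \hline
2 & B\\ \hline
\end{tabular}
\vspace{2mm}
\caption{Two sources for a room assignment. Horizontal lines separate blocks.}
\label{tab:rooms}
\end{table}

Now let $u_0,\dots,u_t$ be consecutive elements, each with a block $\{W(\key{u_i},0),W(\key{u_i},1)\}$. A repair that falsifies
\[
W(\key{u},1)\wedge\Succ(u,v)\wedge W(\key{v},0)
\]
and keeps the value $1$ at some element must keep it at the next. Suppose that other disjuncts penalize the value $0$ at $u_0$ and the value $1$ at $u_t$. Then the repair must choose one of the two penalties, and the chain acts as a Boolean variable.

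The choice disappears if the chain is damaged. If a block is missing, the repair avoids both penalties. If a block is reduced to a single fact, then one penalty is forced and the other is avoidable. This matters because an input database is free to shrink blocks. It could fake a bit that says ``this element has been verified'' by dropping the alternative. It cannot fake the dependency between the two ends of a chain.

\section{Problem Statement}
\label{sec:problem}

For a fixed UCQ $Q$, the {\em certainty problem} $\CERT{Q}$ is the following. Given a database $D$ over the relations of $Q$, is $Q$ certain in $D$? The problem is in \coNP, because a falsifying repair can be guessed and checked. The dichotomy conjecture asserts that, for every CQ $q$, the problem $\CERT{q}$ is in \cP{} or \coNP-complete.

We use the following notation:
\begin{itemize}
\item $\le_m$ and $\le_T$ denote polynomial-time many-one and Turing reducibility.

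\item A problem in \coNP{} is {\em \coNP-intermediate} if it is neither in \cP{} nor \coNP-hard under $\le_T$.

\item A query $Q'$ {\em simulates} $Q$ if $\CERT{Q}\le_m\CERT{Q'}\le_T\CERT{Q}$.

\item A {\em formula} is a CNF over the variables $y_0,y_1,\dots$ with at most three literals per clause. The empty clause is allowed. Indices are written in unary, so the length of a formula bounds its indices.

\item For $A\subseteq\nat$, $\UNSAT{A}$ is the set of unsatisfiable formulas all of whose indices belong to $A$.
\end{itemize}

\section{Complexity of Certainty for Unions}
\label{sec:unions}

Throughout this section, $A$ is an admissible set and $M$ is a polynomial-time counter machine for $A$. We construct a UCQ $Q_M$ and show that $\CERT{Q_M}$ is equivalent to $\UNSAT{A}$.

\subsection{The Query}

The schema contains binary relations $\Next,\Next',\Prev,\Prev'$, a relation $W_p$ of arity $d+2$ for each state $p$, and a ternary relation $C_\sigma$ for each $\sigma\in\{0,1\}^3$. The keys are shown below. We call the last entry of a $W_p$-fact its {\em value}, and we use the abbreviations
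\begin{align*}
\Succ(u,v)&=\Next(\key{u},v)\wedge\Next'(\key{u},v)\wedge\Prev(\key{v},u)\wedge\Prev'(\key{v},u),\\
\Lit_0(x)&=W_{\pin}(\key{x,x,0,\dots,0},0),\\
\Lit_1(x)&=W_{\pacc}(\key{x,0,\dots,0},1).
\end{align*}
The key of a $W_p$-block names a variable $x$ and the contents of the counters. The atoms $\Lit_0(x)$ and $\Lit_1(x)$ refer to the two ends of the chain of $x$.

Let $\bar c=(c_1,\dots,c_d)$ be a tuple of variables, and let $\bar c[j\mapsto e]$ be this tuple with $c_j$ replaced by $e$. The first disjunct of $Q_M$ is
\begin{equation}
\Succ(u,0). \label{d:zero}
\end{equation}
For each state $p$ with instruction $\mathsf{inc}(j,p')$, there is a disjunct
\begin{equation}
W_p(\key{x,\bar c},1)\wedge\Succ(c_j,e)\wedge W_{p'}(\key{x,\bar c[j\mapsto e]},0). \label{d:inc}
\end{equation}
For each state $p$ with instruction $\mathsf{dec}(j,p',p'')$, there are two disjuncts
\begin{gather}
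W_p(\key{x,\bar c[j\mapsto0]},1)\wedge W_{p'}(\key{x,\bar c[j\mapsto0]},0), \label{d:test}\\
W_p(\key{x,\bar c},1)\wedge\Succ(e,c_j)\wedge W_{p''}(\key{x,\bar c[j\mapsto e]},0). \label{d:dec}
\end{gather}
Finally, for each $\sigma\in\{0,1\}^3$, there is a disjunct
\begin{equation}
C_\sigma(\key{x_1,x_2,x_3})\wedge\Lit_{\sigma_1}(x_1)\wedge\Lit_{\sigma_2}(x_2)\wedge\Lit_{\sigma_3}(x_3). \label{d:clause}
\end{equation}

\subsection{The Upper Bound}

We begin with the direction that has to handle arbitrary databases.

\begin{theorem}
\label{thm:upper}
$\CERT{Q_M}\le_m\UNSAT{A}$.
\end{theorem}

\begin{proof}
Given $D$, we compute a formula with indices in $A$ that is satisfiable iff some repair falsifies $Q_M$. Whenever we find that $Q_M$ is certain, we output the empty clause.

\smallskip\noindent{\em Step 1: The successor relation.}
Apply Lemma~\ref{lem:double} to the pair $\Next,\Next'$ and to the pair $\Prev,\Prev'$. This gives a repair of these four relations in which $\Succ$ defines a relation $S$ that is contained in the relation defined by $\Succ$ in any other repair. The four relations occur in $Q_M$ only through $\Succ$. By monotonicity, we may therefore fix this part of the repair.

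The keys make $S$ a partial injective function. If $(u,0)\in S$ for some $u$, then $Q_M$ is certain by~\eqref{d:zero}. Otherwise, the weakly connected component of $0$ in the graph $S$ is a simple directed path $n_0,n_1,\dots,n_L$ with $n_0=0$ and $L\le|D|$.

\smallskip\noindent{\em Step 2: The chains.}
By Lemma~\ref{lem:idle}, we may delete every $W_p$-block that contains a value other than $0$ and $1$. Each $C_\sigma$-fact is a block by itself. What remains to be chosen is one available value for each of the remaining $W_p$-blocks.

We define a directed graph $G$ on these blocks. There is an edge from the $W_p$-block with key $(x,\bar a)$ to the $W_{p'}$-block with key $(x,\bar a')$ if the instruction of $p$ leads from $(p;\bar a)$ to $(p';\bar a')$, where $S$ serves as the successor relation and $0$ as zero. The disjuncts \eqref{d:inc}--\eqref{d:dec} are false iff no edge leads from a block with chosen value $1$ to a block with chosen value $0$.

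We say that $x$ {\em owns} the blocks whose key begins with $x$. Edges only connect blocks with the same owner. A choice of values for the blocks owned by $x$ is {\em legal} if it has no edge from $1$ to $0$. It {\em asserts} the set of those $b\in\{0,1\}$ for which it makes $\Lit_b(x)$ true. Let $\mathcal Z_x$ be the family of sets asserted by legal choices. We can compute $\mathcal Z_x$ in polynomial time by solving four instances of 2-SAT. If some $\mathcal Z_x$ is empty, then $Q_M$ is certain.

A falsifying repair now exists iff we can select $Z_x\in\mathcal Z_x$, for each element $x$ of $D$, such that
\begin{equation}
\text{no fact $C_\sigma(x_1,x_2,x_3)$ of $D$ has $\sigma_j\in Z_{x_j}$ for all $j\in\{1,2,3\}$.} \label{eq:select}
\end{equation}
It suffices to select minimal members. Either $\mathcal Z_x$ has a least member, which we then select, or its minimal members are $\{0\}$ and $\{1\}$. In the second case, we call $x$ {\em contested}.

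\smallskip\noindent{\em Step 3: Every contested element is $n_i$ for some $i\in A$.}
Let $x$ be contested, and let $f_0$ and $f_1$ be legal choices that assert $\{0\}$ and $\{1\}$. Then the blocks $\alpha$ of $\Lit_0(x)$ and $\omega$ of $\Lit_1(x)$ both exist, and
\[
f_0(\alpha)=f_0(\omega)=0,\qquad f_1(\alpha)=f_1(\omega)=1.
\]
Let $X$ be the set of blocks reachable from $\alpha$ in $G$. Since $f_1$ is legal, it is $1$ on all of $X$. Let $f$ be $1$ on $X$ and agree with $f_0$ elsewhere. Then $f$ uses only available values. It is legal, because no edge leaves $X$ and $f_0$ is legal. If $\omega\notin X$, then $f$ asserts the empty set, which is impossible for a contested element. Hence, $G$ has a path from $\alpha$ to $\omega$.

Along this path, each counter changes only along edges of $S$, and it ends at $0$. All counter contents on the path therefore lie in $\{n_0,\dots,n_L\}$. In particular, $x=n_i$ for some $i$. Read each $n_h$ as the number $h$. The zero branch is taken only at $n_0$, and a decrement is possible only at $n_h$ with $h\ge1$. So the path is a run of $M$ from $(\pin;i,0,\dots,0)$ to $(\pacc;0,\dots,0)$, and $i\in A$.

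\smallskip\noindent{\em Step 4: The formula.}
For a contested element $n_i$, let $y_i=b$ stand for the selection $Z_{n_i}=\{b\}$. All other selections are fixed. For each fact $C_\sigma(x_1,x_2,x_3)$, condition~\eqref{eq:select} is then either trivially true or a clause with at most three literals. We output the conjunction of these clauses. Its indices lie in $A$ and are at most $|D|$, so it has polynomial length.\qed
\end{proof}

\subsection{The Lower Bound}

For the converse, we supply a complete chain for every variable.

\begin{theorem}
\label{thm:lower}
$\UNSAT{A}\le_m\CERT{Q_M}$.
\end{theorem}

\begin{proof}
Let $\varphi$ be the input. By running $M$, we check that it is a formula with indices in $A$. If not, we output the empty database. If $\varphi$ contains the empty clause, we output the four facts of $\Succ(1,0)$. Otherwise, we repeat literals so that every clause has exactly three.

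Let $L$ be the largest counter value in the runs of $M$ on the indices of $\varphi$. The database $D$ consists of
\begin{itemize}
\item the facts of $\Succ(h,h+1)$, for $0\le h<L$;
\item the facts $W_p(\key{i,\bar a},0)$ and $W_p(\key{i,\bar a},1)$, for each index $i$ of $\varphi$ and each configuration $(p;\bar a)$ in the run of $M$ on $i$; and
\item the fact $C_\sigma(\key{i_1,i_2,i_3})$, for each clause $(y_{i_1}\neq\sigma_1)\vee(y_{i_2}\neq\sigma_2)\vee(y_{i_3}\neq\sigma_3)$.
\end{itemize}
Since indices are unary and $M$ runs in polynomial time, $D$ can be computed in polynomial time.

Given a satisfying assignment, choose the value of $y_i$ in every block owned by $i$. Disjunct~\eqref{d:zero} is false in $D$. Disjuncts \eqref{d:inc}--\eqref{d:dec} are false in the repair, because they need two different values with the same owner. Moreover, $\Lit_b(i)$ holds iff $y_i=b$, so~\eqref{d:clause} is false as well.

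Conversely, take a falsifying repair and an index $i$. If $\Lit_0(i)$ is false, then the first block of the run on $i$ has value $1$. By \eqref{d:inc}--\eqref{d:dec}, so does every later block, and $\Lit_1(i)$ is true. We can thus give each $y_i$ a value $b$ for which $\Lit_b(i)$ holds. Since~\eqref{d:clause} is false, this assignment satisfies $\varphi$.\qed
\end{proof}

\section{Complexity of Certainty for Single Queries}
\label{sec:single}

We now show that every UCQ is simulated by a single CQ. We first simplify the schema and then remove the disjunction.

\subsection{One Relation and No Constants}

\begin{theorem}
\label{thm:const}
From a UCQ $Q$, one can compute a constant-free UCQ over one relation that simulates $Q$.
\end{theorem}

\begin{proof}
We first pass to one relation $U$. Choose a constant $\#$ and, for each relation $R$, a constant $\ulcorner R\urcorner$ of its own. Encode atoms and facts by
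\[
R(\key{\bar u},\bar v)\ \longmapsto\ U(\key{\ulcorner R\urcorner,\bar u,\#,\dots,\#},\bar v,\#,\dots,\#),
\]
padding the key and the remaining positions to uniform lengths. Let $Q_1$ be the encoding of $Q$. The encoding preserves blocks and matches, so $\CERT{Q}\le_m\CERT{Q_1}$. Conversely, a $U$-fact that encodes no fact is idle for $Q_1$. After deleting the blocks with such facts by Lemma~\ref{lem:idle}, we are left with the encoding of an instance of $\CERT{Q}$.

Next, let $\bar c=(c_1,\dots,c_g)$ list the distinct constants of $Q_1$, and let $\bar z=(z_1,\dots,z_g)$ be new variables. Give $U$ another $g$ key positions at the front. In every atom of $Q_1$, replace each $c_j$ by $z_j$ and prepend $\bar z$. For all $j<j'$, add a disjunct with one atom whose variables are pairwise distinct, except that positions $j$ and $j'$ carry the same variable. Call the result $Q_2$.

Let $D$ be an instance of $\CERT{Q_2}$. If some fact has a repetition among its first $g$ entries, then every repair has such a fact, and $Q_2$ is certain. Otherwise, the added disjuncts are false, and every match lies within one slice $D[\bar b]$. Since slices are repaired independently, $Q_2$ is certain iff, for some $\bar b$, the query $Q_1$ with $\bar c$ replaced by $\bar b$ is certain in $D[\bar b]$. A permutation of the constants that sends $\bar b$ to $\bar c$ turns this question into an instance of $\CERT{Q_1}$. Hence, $\CERT{Q_2}\le_T\CERT{Q_1}$. Prepending $\bar c$ to all facts gives $\CERT{Q_1}\le_m\CERT{Q_2}$.\qed
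\end{proof}

\subsection{Removing the Disjunction}

We conjoin all disjuncts and let a tuple of selector variables decide which one is evaluated on the real data. The others are evaluated on dummy facts. An input database may contain selector values that we did not intend. For these values, all atoms will be doubled, so that Lemma~\ref{lem:double} disposes of them.

\begin{theorem}
\label{thm:union}
From a constant-free UCQ $Q$ over one relation, one can compute a constant-free CQ over one relation that simulates $Q$.
\end{theorem}

\begin{proof}
Let $Q=q_1\vee\dots\vee q_m$ be a query over $U$. We may assume that $m\ge2$ and that the disjuncts have no variables in common. Take new variables $z_0,z_1$ and $\bar s=(s_1,\dots,s_m)$. Let $e_i\in\{z_0,z_1\}^m$ be the tuple that has $z_1$ exactly at position $i$. Let $\bar e$ be the concatenation of the {\em segments} $e_1,\dots,e_m$, and let $\bar e[i\mapsto\bar s]$ be $\bar e$ with the $i$th segment replaced by $\bar s$. Define the prefixes
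\[
\tau_i(\bar s)=(z_0,z_1,\bar e[i\mapsto\bar s],\bar e),\qquad
\tau'_i(\bar s)=(z_0,z_1,\bar e,\bar e[i\mapsto\bar s]).
\]
Let $V$ be the relation $U$ with another $2+2m^2$ key positions at the front. The query $q$ is the conjunction of the following atoms:
\begin{itemize}
\item for each $i$ and each atom $U(\bar u)$ of $q_i$, the atoms $V(\tau_i(\bar s),\bar u)$ and $V(\tau'_i(\bar s),\bar u)$, which form {\em part $i$};
\item for all $i\neq j$, the {\em anchors} $V(\tau_i(e_j),z_0,\dots,z_0)$ and $V(\tau'_i(e_j),z_0,\dots,z_0)$.
\end{itemize}

For the upper bound, let $D$ be a database over $V$. Every atom begins with $z_0,z_1$, and facts that begin with different pairs are repaired independently. So $q$ is certain iff there is a pair $(a_0,a_1)$ of elements of $D$ such that every repair has a match with $z_0=a_0$ and $z_1=a_1$. We test each pair separately. From now on, $z_0$ and $z_1$ denote $a_0$ and $a_1$.

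If some anchor is not a one-element block of $D$, then some repair omits it, and the test fails. Assume that all anchors are one-element blocks. If $a_0=a_1$, then the anchors equal $V(a_0,\dots,a_0)$. Sending all variables to $a_0$ is then a match in every repair, and the test succeeds.

Let $a_0\neq a_1$, so that $e_1,\dots,e_m$ are pairwise distinct. Call $D_0=D[a_0,a_1,\bar e,\bar e]$ the {\em central} slice, and consider part $i$ for a fixed value of $\bar s$.
\begin{itemize}
\item If $\bar s=e_i$, then both prefixes denote the central slice. Part $i$ holds iff $q_i$ is true in the repair of $D_0$.

\item If $\bar s\neq e_i$, then each prefix differs from the central one in exactly one of its $2m$ segments. The position and content of that segment determine $i$, $\bar s$, and which of the two prefixes we have. So the two slices are distinct and are used by no other pair $(i,\bar s)$. Part $i$ holds iff $q_i$ is true in the intersection of their repairs.
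\end{itemize}
In the second case, Lemma~\ref{lem:double} and monotonicity allow us to assume, for all such pairs $(i,\bar s)$ at once, that the intersection is
\[
F(i,\bar s)=D[\tau_i(\bar s)]\sqcap D[\tau'_i(\bar s)].
\]
For $j\neq i$, the anchors put $U(a_0,\dots,a_0)$ into $F(i,e_j)$. This fact satisfies the constant-free query $q_i$. Hence, $q$ has a match with $\bar s=e_j$ iff $q_j$ is true in the repair of $D_0$. The test therefore succeeds iff
\begin{enumerate}
\item there is a tuple $\bar s\notin\{e_1,\dots,e_m\}$ such that $q_i$ is true in $F(i,\bar s)$ for all $i$, or
\item $Q$ is certain in $D_0$.
\end{enumerate}
The first condition can be checked in polynomial time, and the second is one oracle call. This proves $\CERT{q}\le_T\CERT{Q}$.

For the lower bound, let $D_0$ be an instance of $\CERT{Q}$. Take $a_0=0$ and $a_1=1$, and let $D$ consist of the anchors and of $D_0$ as the central slice. No other pair passes the test, since all facts begin with $0,1$. The first condition fails, because the slices involved are empty. So $q$ is certain in $D$ iff $Q$ is certain in $D_0$.\qed
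\end{proof}

Theorems~\ref{thm:upper}--\ref{thm:union} together give the following.

\begin{corollary}
\label{cor:realize}
Every UCQ is simulated by a constant-free CQ over one relation. In particular, from a polynomial-time counter machine for a set $A$, one can compute such a CQ $q_A$ with
\[
\UNSAT{A}\le_m\CERT{q_A}\le_T\UNSAT{A}.
\]
\end{corollary}

\section{Consequences for the Classification}
\label{sec:class}

We now apply Corollary~\ref{cor:realize} to different sets $A$. All CQs in this section are constant-free and use one relation.

\subsection{Intermediate Queries}

The next lemma is a version of delayed diagonalization~\cite{ladner75,schoening82}. Intervals are intervals of integers.

\begin{lemma}
\label{lem:gap}
Assume $\cP\neq\cNP$. There is a computable function $r\colon\nat\to\nat$ with the following property. If $A$ and $B$ are admissible and $[a,r(a)]\subseteq A\setminus B$ for infinitely many $a$, then $\UNSAT{A}\not\le_T\UNSAT{B}$.
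\end{lemma}

\begin{proof}
Let $T_0,T_1,\dots$ enumerate the deterministic Turing machines. For all $e\ge0$ and $a\ge1$, there is a formula of length $n\ge2$, with all indices at least $a$, whose unsatisfiability $T_e$ does not correctly decide within $2^an^a$ steps. Otherwise, we could solve 3-SAT in polynomial time by adding $a$ to all indices and running $T_e$. Let $\varphi_{e,a}$ be the first such formula, which we can find by exhaustive search. Put $r(0)=0$ and
\[
r(a)=\max_{e\le a}|\varphi_{e,a}|^a\qquad(a\ge1).
\]

Suppose that $\UNSAT{A}\le_T\UNSAT{B}$. Let $T_e$ be the machine that runs the reduction and answers each oracle call itself, by checking that the indices lie in $B$ and trying all assignments. This machine decides $\UNSAT{A}$. There is a constant $c\ge1$ such that, on inputs of length $n\ge2$, all oracle calls have length at most $n^c$ and $T_e$ takes at most $2^{|B\cap[0,n^c]|}\,n^c$ steps.

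Choose $a\ge\max(e,c)$ with $[a,r(a)]\subseteq A\setminus B$, and let $n=|\varphi_{e,a}|$. The indices of $\varphi_{e,a}$ lie in $[a,n]\subseteq A$, so $T_e$ correctly decides whether it is unsatisfiable. Since $n^c\le r(a)$, we have $|B\cap[0,n^c]|\le a$. Thus, $T_e$ answers within $2^an^a$ steps, contrary to the choice of $\varphi_{e,a}$.\qed
\end{proof}

\begin{theorem}
\label{thm:main}
Assume $\cP\neq\cNP$. There are CQs $q^0,q^1,\dots$ such that the problems $\CERT{q^k}$ are \coNP-intermediate and pairwise incomparable under $\le_T$.
\end{theorem}

\begin{proof}
Fix a counter machine that computes the function $r$ of Lemma~\ref{lem:gap} in an initially empty counter. Let $t(a)$ be its number of steps on input $a$, so that $t(a)\ge r(a)$. Define $a_0=1$, $a_{j+1}=a_j+t(a_j)+1$, and
\[
A_k=\bigcup\big\{\,[a_j,a_{j+1}-1]\ :\ j\equiv2^k \ (\mathrm{mod}\ 2^{k+1})\,\big\}.
\]
The sets $A_k$ are pairwise disjoint, and each contains $[a_j,r(a_j)]$ for infinitely many $j$.

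Each $A_k$ is admissible. On input $i\ge1$, a counter machine computes $a_0,a_1,\dots$ in turn and keeps $j$ modulo $2^{k+1}$ in its state. In round $j$, it runs the machine for $r$ on $a_j$ for at most $i$ steps. This either yields $a_{j+1}\le i$ or shows that $a_j\le i<a_{j+1}$. There are at most $i$ rounds. Each takes $O(i)$ steps, including the copying and clearing of counters.

Let $q^k=q_{A_k}$. By Lemma~\ref{lem:gap} and Corollary~\ref{cor:realize}, the problems $\CERT{q^k}$ are pairwise incomparable. A problem in \cP{} would reduce to all the others, and all the others would reduce to a \coNP-hard one. So all of them are \coNP-intermediate.\qed
\end{proof}

\begin{corollary}
The dichotomy conjecture holds if and only if $\cP=\cNP$.
\end{corollary}

\subsection{A Quasi-polynomial Query}

Under a stronger assumption, no diagonalization is needed. The {\em exponential time hypothesis} (ETH) states that, for some $\delta>0$, 3-SAT with $k$ variables cannot be solved in time $O(2^{\delta k})$~\cite{ip01}.

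\begin{theorem}
\label{thm:eth}
Let $A$ be the set of numbers with exactly two ones in binary notation. Then $\CERT{q_A}$ can be solved in time $n^{O(\log n)}$. Under ETH, it cannot be solved in time $n^{o(\log n)}$, and it is \coNP-intermediate.
\end{theorem}

\begin{proof}
The set $A$ is admissible by repeated halving, and it has $\binom h2$ elements below $2^h$. A formula of length $n$ with indices in $A$ thus has $O(\log^2n)$ variables. Exhaustive search and Corollary~\ref{cor:realize} give the upper bound.

For the lower bound, take a 3-CNF with $k$ variables and $O(k^3)$ clauses. Rename its variables using the first $k$ elements of $A$, which are of size $2^{O(\sqrt k)}$. Corollary~\ref{cor:realize} produces a database of size $2^{O(\sqrt k)}$ in time $2^{O(\sqrt k)}$. An $n^{o(\log n)}$ algorithm for $\CERT{q_A}$ would then solve 3-SAT in time $2^{o(k)}$. Finally, if $\CERT{q_A}$ were \coNP-hard, the upper bound would put 3-SAT in quasi-polynomial time, which also contradicts ETH.\qed
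\end{proof}

\subsection{Recognizing the Easy Queries}

For self-join-free queries, the complexity can be read off the query by an algorithm~\cite{kw17}. This fails in general, even if intermediate queries are excluded.

\begin{theorem}
\label{thm:meta}
Assume $\cP\neq\cNP$. It is undecidable whether $\CERT{q}$ is in \cP{} for a given CQ $q$, even under the promise that it is in \cP{} or \coNP-complete.
\end{theorem}

\begin{proof}
Given a counter machine $M'$, let $A$ be the set of all $i$ such that $M'$ does not halt on input $0$ within $i$ steps. A polynomial-time counter machine for $A$, and hence $q_A$, can be computed from $M'$. If $M'$ halts, then $A$ is finite and $\CERT{q_A}$ is in \cP. Otherwise, $A=\nat$ and $\CERT{q_A}$ is \coNP-complete.\qed
\end{proof}

Our last result needs no complexity assumption. We interpret first-order sentences over the active domain of the database. A Turing machine is {\em mortal} if it halts from every configuration, including those with infinitely many non-blank cells. Hooper proved that mortality is undecidable~\cite{hooper66}. By K\"onig's lemma, a machine is mortal iff the lengths of all its runs have a common bound.

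\begin{theorem}
\label{thm:fo}
It is undecidable whether $\CERT{q}$ is first-order definable for a given CQ $q$.
\end{theorem}

\begin{proof}
Take a Turing machine with at least one instruction. We view its tape as two stacks: one holds the cells to the left of the head, and the other holds the remaining cells. Tape symbols are constants. Let
\[
\Pop(u,g,v)=K(\key{u},g,v)\wedge K'(\key{u},g,v)
\]
express that stack $u$ consists of $g$ on top of stack $v$. For an instruction that reads $g$ in state $p$, writes $g'$, enters $p'$, and moves right, take the disjunct
\[
W_p(\key{u,v,y},1)\wedge\Pop(v,g,v')\wedge\Pop(u',g',u)\wedge E(\key{y,y'})\wedge W_{p'}(\key{u',v',y'},0).
\]
For a left move, take one such disjunct for each tape symbol $h$, with the two occurrences of $\Pop$ replaced by
\[
\Pop(v,g,w)\wedge\Pop(w',g',w)\wedge\Pop(u,h,u')\wedge\Pop(v',h,w').
\]
Let $Q$ be the union of these disjuncts, and let $q$ be the CQ obtained from $Q$ by Theorems~\ref{thm:const} and~\ref{thm:union}. We show that $\CERT{q}$ is first-order definable iff the machine is mortal.

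As in Steps 1 and 2 of Theorem~\ref{thm:upper}, we fix $\Pop$ by Lemma~\ref{lem:double} and delete the $W_p$-blocks with values other than $0$ and $1$. The disjuncts then define a graph $G$ on the remaining $W_p$-blocks, and a repair falsifies $Q$ iff it has no edge from value $1$ to value $0$. The graph $G$ is first-order definable in the database. The query $Q$ is certain iff $G$ has a path from a block whose only value is $1$ to a block whose only value is $0$. Indeed, if there is no such path, we choose $1$ exactly in the blocks reachable from blocks of the first kind.

Suppose that the machine is mortal. Since $\Pop$ is a function of its first argument, each element determines an infinite stack: follow $\Pop$ as long as it yields tape symbols, and then pad with blanks. Under this reading, every edge of $G$ is a step of the machine. So paths in $G$ have bounded length, and $\CERT{Q}$ is defined by a first-order sentence that mentions only constants of $Q$.

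This property passes through the reductions of Section~\ref{sec:single}. In the first half of Theorem~\ref{thm:const}, the decoded database is first-order definable. In the second half, we test for repetitions, replace the constants of the sentence by existentially quantified variables $\bar z$, and relativize it to the slice $D[\bar z]$. In Theorem~\ref{thm:union}, we quantify existentially over $z_0,z_1$. The tests on anchors and the first condition are first-order, and the second condition is the previous sentence relativized to the central slice. Hence, $\CERT{q}$ is first-order definable.

Now suppose that the machine is not mortal. For $L\ge1$, take a run with $L$ steps and cut both initial stacks to length $L+1$. Let $(p_t,u_t,v_t)$, for $0\le t\le L$, be the resulting configurations, and use the finite stack contents as constants. For a bit string $b_1\dots b_L$, form the database with
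\begin{itemize}
\item the facts of $\Pop(gw,g,w)$, for all nonempty suffixes $gw$ of the words $u_t,v_t$;
\item the facts $E(\key{(t-1,b),(t,b\oplus b_t)})$, for $1\le t\le L$ and $b\in\{0,1\}$; and
\item a $W_{p_t}$-block with key $(u_t,v_t,(t,b))$ and values $0$ and $1$, for all $t$ and $b$, except that the block for $(0,0)$ has only the value $1$ and the block for $(L,1)$ has only the value $0$.
\end{itemize}
This database has polynomial size, and $Q$ is certain in it iff the string has odd parity. The presence of each fact depends on at most one bit. The many-one reductions of Section~\ref{sec:single} only rewrite individual facts and add fixed ones. A first-order definition of $\CERT{q}$ would therefore yield circuits of constant depth and polynomial size for parity. Such circuits do not exist~\cite{fss84}.\qed
\end{proof}

\section{Related Work}
\label{sec:related}

Repairs and consistent answers were introduced by Arenas, Bertossi, and Chomicki~\cite{abc99}. The classification of individual queries under primary keys began with Fuxman and Miller~\cite{fm07}. For self-join-free queries, dichotomies were proved for two atoms~\cite{kp12}, for simple keys~\cite{ks14}, and finally in general~\cite{kw17}. The fact behind Lemma~\ref{lem:double} is implicit in the first-order rewritings of this literature. For queries with self-joins, the closest results are the classifications in~\cite{kow21,kow24,pss24} and the fixpoint algorithm in~\cite{fpss23}. The queries constructed here lie outside the classified families.

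Earlier work explained why the conjecture should be hard to {\em prove}. Fontaine showed that a dichotomy for unions under key constraints would imply the dichotomy for conservative constraint satisfaction problems~\cite{fontaine15}. Lutz and Wolter related other classes of constraints to constraint satisfaction~\cite{lw15}.

Non-dichotomy results usually simulate every problem in \cNP{} and then invoke Ladner's theorem~\cite{ladner75}. Examples are monotone monadic SNP with inequality~\cite{fv98} and ontology-mediated queries with functional roles~\cite{lw12}. The latter also uses functionality to control the shape of the input. These constructions rely on guessed predicates that the input cannot prescribe, whereas a database can prescribe any part of its repair. Bodirsky and Guzm\'an-Pro study the same obstacle for extensional ESO, and show that this logic lacks the full power of \cNP{} unless $\comp{E}=\comp{NE}$~\cite{bg25}.

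The forcing chains resemble the counters in the lower bounds for HyperLTL repair~\cite{bf19}. The two notions of repair are close. A repaired Kripke structure keeps at least one transition from each state, and a repaired database keeps one fact for each key. Merging several rules into one by selector variables is known from Datalog~\cite{gp03}. The additional point in Theorem~\ref{thm:union} is that the merged query gains no complexity on unintended inputs. The use of mortality in Theorem~\ref{thm:fo} follows undecidability proofs for Datalog boundedness~\cite{hkmv95}.

\section{Conclusion and Future Work}
\label{sec:conclusion}

We have shown that, unless $\cP=\cNP$, consistent query answering under primary keys has no dichotomy between \cP{} and \coNP-completeness, even for constant-free conjunctive queries over one relation. Unions of conjunctive queries realize no further degrees of complexity. Neither the first-order cases nor, unless $\cP=\cNP$, the tractable cases can be recognized by an algorithm.

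Our queries have many atoms and wide composite keys. It remains open whether a dichotomy holds for binary relations, or for keys that consist of a single position. One could also ask for the smallest number of atoms in an intermediate query, which by~\cite{kp12,pss24} is at least three. Finally, the chains preserve the existence of falsifying repairs but not their number, so the corresponding counting problem needs a separate analysis.

\begin{thebibliography}{99}

\bibitem{ak09} F.~N. Afrati and P.~G. Kolaitis. Repair checking in inconsistent databases: algorithms and complexity. In {\em ICDT}, 2009.

\bibitem{abc99} M.~Arenas, L.~Bertossi, and J.~Chomicki. Consistent query answers in inconsistent databases. In {\em PODS}, 1999.

\bibitem{bg25} M.~Bodirsky and S.~Guzm\'an-Pro. On the computational power of extensional ESO. arXiv:2511.08515, 2025.

\bibitem{bf19} B.~Bonakdarpour and B.~Finkbeiner. Program repair for hyperproperties. In {\em ATVA}, 2019. Also on arXiv, 2021.

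\bibitem{cm05} J.~Chomicki and J.~Marcinkowski. Minimal-change integrity maintenance using tuple deletions. {\em Information and Computation}, 197, 2005.

\bibitem{fv98} T.~Feder and M.~Y. Vardi. The computational structure of monotone monadic SNP and constraint satisfaction: a study through Datalog and group theory. {\em SIAM Journal on Computing}, 28(1), 1998.

\bibitem{fpss23} D.~Figueira, A.~Padmanabha, L.~Segoufin, and C.~Sirangelo. A simple algorithm for consistent query answering under primary keys. In {\em ICDT}, 2023.

\bibitem{fontaine15} G.~Fontaine. Why is it hard to obtain a dichotomy for consistent query answering? {\em ACM Transactions on Computational Logic}, 16(1), 2015.

\bibitem{fss84} M.~Furst, J.~B. Saxe, and M.~Sipser. Parity, circuits, and the polynomial-time hierarchy. {\em Mathematical Systems Theory}, 17, 1984.

\bibitem{fm07} A.~Fuxman and R.~J. Miller. First-order query rewriting for inconsistent databases. {\em Journal of Computer and System Sciences}, 73(4), 2007.

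\bibitem{gp03} G.~Gottlob and C.~H. Papadimitriou. On the complexity of single-rule datalog queries. {\em Information and Computation}, 183(1), 2003.

\bibitem{hkmv95} G.~G. Hillebrand, P.~C. Kanellakis, H.~G. Mairson, and M.~Y. Vardi. Undecidable boundedness problems for Datalog programs. {\em Journal of Logic Programming}, 25(2), 1995.

\bibitem{hooper66} P.~K. Hooper. The undecidability of the Turing machine immortality problem. {\em Journal of Symbolic Logic}, 31(2), 1966.

\bibitem{ip01} R.~Impagliazzo and R.~Paturi. On the complexity of $k$-SAT. {\em Journal of Computer and System Sciences}, 62(2), 2001.

\bibitem{kp12} P.~G. Kolaitis and E.~Pema. A dichotomy in the complexity of consistent query answering for queries with two atoms. {\em Information Processing Letters}, 112(3), 2012.

\bibitem{kow21} P.~Koutris, X.~Ouyang, and J.~Wijsen. Consistent query answering for primary keys on path queries. In {\em PODS}, 2021.

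\bibitem{kow24} P.~Koutris, X.~Ouyang, and J.~Wijsen. Consistent query answering for primary keys on rooted tree queries. {\em Proceedings of the ACM on Management of Data}, 2, 2024.

\bibitem{ks14} P.~Koutris and D.~Suciu. A dichotomy on the complexity of consistent query answering for atoms with simple keys. In {\em ICDT}, 2014.

\bibitem{kw17} P.~Koutris and J.~Wijsen. Consistent query answering for self-join-free conjunctive queries under primary key constraints. {\em ACM Transactions on Database Systems}, 42(2), 2017.

\bibitem{ladner75} R.~E. Ladner. On the structure of polynomial time reducibility. {\em Journal of the ACM}, 22(1), 1975.

\bibitem{lw12} C.~Lutz and F.~Wolter. Non-uniform data complexity of query answering in description logics. In {\em KR}, 2012.

\bibitem{lw15} C.~Lutz and F.~Wolter. On the relationship between consistent query answering and constraint satisfaction problems. In {\em ICDT}, 2015.

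\bibitem{minsky67} M.~Minsky. {\em Computation: Finite and Infinite Machines}. Prentice-Hall, 1967.

\bibitem{pss24} A.~Padmanabha, L.~Segoufin, and C.~Sirangelo. A dichotomy in the complexity of consistent query answering for two atom queries with self-join. {\em Proceedings of the ACM on Management of Data}, 2, 2024.

\bibitem{schoening82} U.~Sch\"oning. A uniform approach to obtain diagonal sets in complexity classes. {\em Theoretical Computer Science}, 18, 1982.

\end{thebibliography}

\end{document}
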